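\documentclass[10pt,english]{smfart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,smfthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\hY}{\widehat Y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}

\title{Universal torsors and rational points of bounded height on general cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider smooth cubic surfaces over $\Q$ whose $27$ lines have Galois group $W(E_6)$, a condition satisfied by $100\%$ of cubic surfaces. We prove that such a surface has $O(B^{13/9})$ rational points of height at most $B$. The best exponent known before was Salberger's $12/7$. The proof applies the determinant method to an eightfold of degree $372$ obtained from a universal torsor. Galois symmetry forces its subvarieties over $\Q$, other than curves, to have large degree. This allows the method to descend from the eightfold to points at the cost of a single step.
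\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article gives a new unconditional upper bound for the number of rational points of bounded height on a general cubic surface. We lift the points to a universal torsor and construct the auxiliary hypersurfaces there.

A point of $\P^n(\Q)$ is identified with a primitive integral vector $y$, up to sign. Its \textit{height} is $H(y)=|y|=\max_i|y_i|$. For a subvariety $V$ of $\P^n$, we write
\[S(V;B)=\{y\in V\cap\P^n(\Q)\mid H(y)\leqslant B\}.\]

\subsection{History of the problem}
Let $X\subset\P^3_\Q$ be a smooth cubic surface and $U$ the complement of its lines. Manin's conjecture \cite{FMT} predicts that $\#S(U;B)\ll_{X,\epsilon}B^{1+\epsilon}$.

\subsubsection{}
The known bounds for arbitrary $X$ come from the determinant method of Bombieri and Pila \cite{BoP}. Heath-Brown \cite{HB02} obtained the exponent $52/27+\epsilon$ with his $p$-adic version. Salberger's global version gives $\sqrt3+\epsilon$ \cite{Sal23}, and he refined this in \cite{Sal15} to
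\begin{equation}\label{salberger}
\#S(U;B)\ll_\epsilon B^{12/7+\epsilon}.
\end{equation}
Liu \cite{Liu} bounds the contribution of the conics in the auxiliary intersection, over any number field, by counting conics of bounded height. A proof of the uniform dimension growth conjecture in degree three has been announced by Huang and Liu \cite{HL}. That conjecture includes the points on lines, and its exponent for surfaces is $2$.

\subsubsection{}
Smaller exponents have required either special geometry or an unproved hypothesis. Heath-Brown obtained $4/3+\epsilon$ when $X$ contains three coplanar rational lines \cite{HB97}. He obtained the same exponent for all $X$ under a conjecture on ranks of elliptic curves \cite{HB98a}; see also \cite{GH}. For diagonal surfaces he obtained $3/2+\epsilon$ under hypotheses on Hasse--Weil $L$-functions that include the Riemann hypothesis \cite{HB98b}. A general cubic surface has no line or conic over $\Q$, and for it \eqref{salberger} has remained the best unconditional bound.

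\subsection{Main results}
We call $X$ \textit{Galois general} if the Galois group of its $27$ lines is the full Weyl group $W=W(E_6)$. The generic cubic surface has this group \cite{Har}. By Hilbert's irreducibility theorem \cite[Chap.~13]{Ser}, $100\%$ of the integral cubic forms in four variables, ordered by height, therefore define Galois general surfaces. No rational point of such a surface lies on a line, since it would lie on all $27$.

\begin{theo}\label{main}
Let $X\subset\P^3_\Q$ be a Galois general smooth cubic surface. Then, for $B\geqslant1$,
\[\#S(X;B)\ll_XB^{13/9}.\]
\end{theo}

Here $13/9=1.444\ldots$, while $12/7=1.714\ldots$. The theorem does not reach the conjectured exponent $1$ or the conditional exponent $4/3$. Unlike \eqref{salberger}, it needs the Galois hypothesis and its constant depends on $X$.

Each universal torsor of $X$ gives a projective eightfold $Y\subset\P^{26}_\Q$, which is a form of the $\proj$ of the Cox ring. Every point of $S(X;B)$ lifts to a point of height $O(B^{1/3})$ on one of finitely many such eightfolds. Theorem \ref{main} follows from the next result.

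\begin{theo}\label{torsor theorem}
For each such $Y$, every $\epsilon>0$ and every $P\geqslant1$, we have $\#S(Y;P)\ll_{Y,\epsilon}P^{4.333+\epsilon}$.
\end{theo}

\subsection{The role of universal torsors}
\subsubsection{}
On a variety of dimension $k$ and degree $D$, the determinant method divides the points of height at most $P$ into about $P^{(k+1)/D^{1/k}}$ congruence classes, each lying on an auxiliary hypersurface. For $X$ this gives $B^{\sqrt3}$ classes. The eightfold $Y$ has degree $372$, and with $P=B^{1/3}$ it needs only about $B^{3/372^{1/8}}=B^{1.431\ldots}$ classes.

However, a class is then only known to lie on a sevenfold. We must descend through seven more dimensions with essentially the same classes. This requires three ingredients.
\begin{enumerate}
\item Subvarieties of $Y$ over $\Q$, other than curves, have large degree (Theorem \ref{degrees}).
\item Lines and conics of $Y$ carry few points, which we prove by an induction on the height (Proposition \ref{exceptional}).
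\item The same classes can be reused on auxiliary varieties, although these depend on the classes and may have bad reduction there (Lemma \ref{step}).
\end{enumerate}
The classes are finer in the direction of $X$ than along the fibres of $Y$. This compensates for possible surfaces of degree $5$ and curves of degree $3$ in $Y$.

\subsubsection{}
Several ideas come from earlier work. Salberger \cite{Sal98} and Peyre \cite{Pey} made universal torsors a tool for counting points. Ellenberg and Venkatesh \cite{EV} and Heath-Brown and Testa \cite{HBT} combined the determinant method with descent along finite covers of curves. Determinants for several primes at once appear in \cite{Sal07}, and the comparison of auxiliary varieties for different moduli is an idea of Salberger connected with his global method. Boxes of unequal sides are used in \cite{HB09}. The covering of a conic by lattices goes back to \cite{HB97}. As in \cite{Liu}, we separate curves of small height, which are few, from the others, which carry few points.

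\subsection{Organization of the article}
Section \ref{sec torsor} constructs $Y$ and lifts the rational points. Section \ref{sec degree} bounds the degrees of its subvarieties. Section \ref{sec curves} treats lines and conics. Section \ref{sec det} constructs the determinants, and Section \ref{sec proof} iterates them to prove the two theorems.

\section{Universal torsors and heights}\label{sec torsor}
In this section, we define the eightfold $Y$ and compare its height with that of $X$. From now on, $X$ is Galois general and $X(\Q)\ne\varnothing$.

\subsection{The lines and the Cox ring}
\subsubsection{}\label{lines}
Put $\overline X=X_{\overline\Q}$ and $A=-K_X$. We use the following classical facts \cite[Chap.~8, 9]{Dol}.

The lattice $\Pic\overline X$ is unimodular of rank $7$ and is generated by the lines $\ell$, whose sum is $9A$. Its $W$-invariant part is $\Z A$. The orbit of any other class has $27$ elements or at least $72$. The classes fixed by the stabilizer of $\ell$ form $\Z\ell+\Z A$.

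A class $\nu$ is nef if and only if $\nu\cdot\ell\geqslant0$ for all $\ell$. The nef cone is spanned by the $27$ classes of conics and the $72$ classes of twisted cubics. A nonzero nef class satisfies $A\cdot\nu\geqslant2$.

For $s=1,\ldots,6$, the orbit of a set of $s$ mutually skew lines has respectively $27$, $216$, $720$, $1080$, ($216$ or $432$), and $72$ elements. Six skew lines form a \textit{sixer}, and its stabilizer permutes them as $S_6$. Five skew lines lie in at most one sixer. A pencil of conics has five singular members. Its stabilizer acts on these five pairs of lines by the even signed permutations.

\subsubsection{}\label{cox}
We grade the Cox ring $\overline R=\bigoplus_LH^0(\overline X,L)$ by $A\cdot L$. It is generated by $27$ elements $d_\ell$ of degree $1$, where $d_\ell$ is a section with divisor $\ell$ \cite{BP}. Its ideal of relations is generated by quadrics \cite{SX,TVV}. It has dimension $9$, and it is factorial \cite{EKW} and Cohen--Macaulay \cite{Pop,GOST}. Its canonical module is $\overline R$ shifted by $K_X$ \cite{HK}.

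The next lemma is known, and we include the short calculation.

\begin{lemm}\label{372}
The variety $\proj\overline R\subset\P^{26}$ has degree $372$. The degree of each of its prime divisors is a multiple of $372$.
\end{lemm}
\begin{proof}
An effective class is uniquely the sum of a nef class, which carries all its sections, and a nonnegative combination of mutually skew lines orthogonal to that class. Listing these decompositions gives $\dim\overline R_1=27$ and
\begin{align*}
\dim\overline R_2&=(27+216)+27\cdot2=297,\\
\dim\overline R_3&=(27+432+720)+270\cdot2+72\cdot3+4=1939.
\end{align*}
The ring is Gorenstein with $a$-invariant $-3$. Thus its Hilbert series is $h(t)/(1-t)^9$, where $h$ is palindromic of degree $6$. The values above give $h$ the coefficients $1,18,90,154,90,18,1$, whose sum is $372$. By factoriality, each prime divisor is cut out by a single form.
\end{proof}

\subsection{The projective torsor}
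\subsubsection{}\label{def Y}
Let $T$ be the $\Q$-torus with character group $\Pic\overline X$. By \cite{CTS}, there are finitely many universal torsors $\cT\to X$ under $T$ such that the images of the sets $\cT(\Q)$ cover $X(\Q)$. Fix one of them.

The ring $R=H^0(\cT,\mathcal O_\cT)$ is a $\Q$-form of $\overline R$, and $\cT$ is open in $\hY=\spec R$; see \cite{DP}. The grading comes from a cocharacter $\lambda$ of $T$ defined over $\Q$. A basis of $R_1$ gives embeddings
\[\hY\subset\mathbb A^{27}_\Q,\qquad Y=\proj R\subset\P^{26}_\Q.\]
The $d_\ell$ are linear forms over $\overline\Q$. Up to scalars, the Galois group permutes them as it permutes the lines. Let $\Nm$ be an integral form proportional to $\prod_\ell d_\ell$, and let $Y^\circ\subset Y$ be the locus $\Nm\ne0$. Since the Galois action is transitive, \textit{every rational point of $Y$ lies in $Y^\circ$}.

The coordinates of $\P^3$ pull back to elements of $R_3$, which we represent by integral cubic forms $F_0,\ldots,F_3$. They define a morphism
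\[\pi\colon Y^\circ\longrightarrow U,\]
which is a torsor under the $6$-dimensional torus $T/\lambda(\mathbb G_m)$. For a subvariety $Z\subset Y$ meeting $Y^\circ$, we write $\pi(Z)$ for the closure of $\pi(Z\cap Y^\circ)$.

We will use two consequences of the definition of the Cox ring. First, the $F_i$ span the same space as the products $d_\ell d_{\ell'}d_{\ell''}$ with $\ell+\ell'+\ell''\sim A$. Second, we have the implication
\begin{equation}\label{monomials}
\sum_\ell c_\ell\ell\sim0\ \Longrightarrow\ \prod_\ell d_\ell^{c_\ell}=\pi^*g\ \text{ for a function $g$ with divisor }\sum_\ell c_\ell\ell.
\end{equation}

\subsubsection{}
The Picard rank of $X$ is one, so a lift can be balanced at all places at once.

\begin{prop}\label{lifting}
Every point $x$ in the image of $\cT(\Q)$ equals $\pi(y)$ for some $y\in Y(\Q)$ with $H(y)\ll_YH(x)^{1/3}$.
\end{prop}
\begin{proof}
For each place $v$, the map $\cT(\Q_v)\to X(\Q_v)$ is open, its image is compact, and its nonempty fibres are orbits of $T(\Q_v)$. Hence $\cT(\Q_v)=T(\Q_v)\Omega_v$ for a compact set $\Omega_v$. For almost all $p$ we may take $\Omega_p=\cT(\Z_p)$ on a fixed model, by the properness of $X$, Lang's theorem and Hensel's lemma.

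Let $\mathbf A$ denote the ad\`eles of $\Q$. The group of rational characters of $T$ has rank one, so $T(\mathbf A)/T(\Q)\lambda(\R_{>0})$ is compact \cite[Theorem 5.6]{PR}. After translation by $T(\Q)$, a rational lift of $x$ therefore has the form $y=\lambda(t)\omega$, where $t\in\R_{>0}$ and $\omega$ lies in a fixed compact subset of $\cT(\mathbf A)$.

The functions $\prod_v\max_i|\omega_i|_v$ and $\prod_v\max_i|F_i(\omega)|_v$ are continuous and positive on $\cT(\mathbf A)$. Thus $H(y)\asymp t$ and $H(x)\asymp t^3$.
\end{proof}

\section{Degrees of subvarieties}\label{sec degree}
In this section, we prove the geometric estimate on which the argument rests.

\begin{theo}\label{degrees}
Let $Z\subset Y$ be a geometrically integral closed subvariety over $\Q$ that meets $Y^\circ$. Put $\rho=\dim\pi(Z)$ and $j=\dim Z-\rho$. Then $\deg Z$ is at least the corresponding entry of the table
\[
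\begin{array}{c|ccccc}
 &j=0&j=1&j=2,3,4&j=5&j=6\\ \hline
\rho=0&1&18&144&144&216\\
\rho=1&1&18&144&144&372\\
\rho=2&5&15&120&372&372
\end{array}
\]
In particular, $\deg Z\geqslant5$ if $Z$ is a surface.
\end{theo}

\subsection{Subvarieties of the fibres}
We compute the degree of a subvariety of a fibre from its boundary, on which the Galois group has large orbits.

\begin{lemm}\label{fibres}
Let $\kappa$ be an extension of $\Q$ in which $\Q$ is algebraically closed, and let $x\in U(\kappa)$. Let $V\subset Y_\kappa$ be the closure of a nonempty subvariety of $\pi^{-1}(x)$ of pure dimension $j\geqslant1$. Then $\deg V\geqslant18$. Moreover, $\deg V\geqslant144$ if $j\geqslant2$, and $\deg V\geqslant216$ if $j=6$.
\end{lemm}
\begin{proof}
The Galois group of $\kappa$ acts on the lines through all of $W$. By a \textit{boundary divisor} we mean a prime divisor $E$ of the normalization of $V_{\overline\kappa}$ on which some $d_\ell$ vanishes. At least one exists.

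The monomials in \eqref{monomials} are nonzero constants on $V$. By unimodularity, there is a class $\nu_E\in\Pic\overline X$ with $\ord_Ed_\ell=\nu_E\cdot\ell$ for all $\ell$. It is nonzero and nef. Taking the degree of the divisor of $\prod_\ell d_\ell$ gives
\begin{equation}\label{boundary}
\deg V=\frac13\sum_E(A\cdot\nu_E)\deg E.
\end{equation}
The Galois group permutes the terms of this sum.

Let $\Phi(E)=\{\ell\mid\nu_E\cdot\ell=0\}$. It indexes the coordinates that do not vanish on $E$. The image of $E$ has dimension $j-1$, so $\#\Phi(E)\geqslant j$. If $\nu_E^2=0$, then $\Phi(E)$ consists of the ten lines in a pencil of conics. Otherwise it consists of mutually skew lines, by the Hodge index theorem. In both cases its orbit has at least $27$ elements, and so $\deg V\geqslant27\cdot\frac23=18$.

Now suppose $j\geqslant2$. Fix a boundary divisor $E$ and put $\Phi=\Phi(E)$. Let $V'$ be the union of the images of the boundary divisors having this same set $\Phi$. It has pure dimension $j-1\geqslant1$ and is stable under the Galois stabilizer of $\Phi$.

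\textbf{Case I. --} Suppose that $\Phi$ consists of $s$ skew lines with $2\leqslant s\leqslant5$. Its orbit contributes at least $216\cdot\frac23=144$ to \eqref{boundary}.

\textbf{Case II. --} Suppose that $\Phi$ consists of the five pairs $\ell_i,\ell_i'$ of a pencil of conics. On $V'$ the five products $d_{\ell_i}d_{\ell'_i}$ have constant nonzero ratios. Let $E'$ be a prime divisor of the normalization of $V'$ on which one of the ten coordinates vanishes. The five products vanish along $E'$ to the same order $c(E')\geqslant1$. The divisor of their product gives
\[\deg V'=\frac12\sum_{E'}c(E')\deg E'.\]
The coordinates that do not vanish on $E'$ form a set of $t\geqslant1$ elements, with at most one from each pair. For $t=1,\ldots,5$, its orbit under the even signed permutations has $10,40,80,80,16$ elements. If $t=1$, both members of some pair vanish, so $c(E')\geqslant2$. Hence $\deg V'\geqslant8$, and the orbit of $\Phi$ contributes at least $27\cdot\frac23\cdot8=144$.

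\textbf{Case III. --} Suppose that $\Phi=\{\ell_1,\ldots,\ell_6\}$ is a sixer. Then $\nu_E$ is a multiple of the class of a twisted cubic, so the orbit of $\Phi$ contributes at least $72\deg V'$. This suffices unless $V'$ is a linear space.

In that case, the six hyperplanes $d_{\ell_i}=0$ of $V'$ are not all equal, since the coordinates have no common zero. By the action of $S_6$, they are pairwise distinct. So $V'$ has a point at which $d_{\ell_6}$ vanishes and $d_{\ell_1},\ldots,d_{\ell_5}$ do not. A component of $V\cap\{d_{\ell_6}=0\}$ through this point gives a boundary divisor $E_1$ such that $\Phi(E_1)$ contains $\ell_1,\ldots,\ell_5$ but not $\ell_6$. This set is not a sixer, so Case I or Case II applies to $E_1$.

Finally, if $j=6$, then $V$ is the closure of a whole torus orbit. Its boundary divisors correspond to the extremal rays of the nef cone. Cases II and III both occur, and $\deg V\geqslant144+72$.
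\end{proof}

\subsection{Surfaces dominating $X$}
To pass from fibres to total spaces, we compare the degree of a surface in $Y$ with its degree over $X$.

\begin{lemm}\label{surfaces}
Let $Z\subset Y_{\overline\Q}$ be an integral surface meeting $Y^\circ$ that dominates $X$ with degree $n$. Then $\deg Z\geqslant5n/6$. If $Z$ is defined over $\Q$, then $\deg Z\geqslant5$.
\end{lemm}
\begin{proof}
Choose a resolution $\widetilde Z$ of $Z$ on which $\pi$ extends to a morphism $f\colon\widetilde Z\to\overline X$. If $Z$ is defined over $\Q$, we choose it over $\Q$. Let $M$ be the pullback of the hyperplane class of $\P^{26}$.

By \eqref{monomials}, each prime divisor $E$ of $\widetilde Z$ has a class $\nu_E\in\Pic\overline X$ such that
\[\ord_Ed_\ell=\ord_Ef^*\ell+\nu_E\cdot\ell\qquad\text{for all }\ell.\]
All but finitely many $\nu_E$ are zero. The lines generate $\Pic\overline X$, so for every class $L$ we have
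\begin{equation}\label{pullback}
(A\cdot L)M\equiv f^*L+\sum_E(\nu_E\cdot L)E.
\end{equation}
Pushing forward gives
\begin{equation}\label{pushforward}
(A\cdot L)f_*M=nL+\sum_E(\nu_E\cdot L)f_*E.
\end{equation}

We record some signs. For each $E$ there is a triangle of lines not containing $f(E)$. Summing over its three lines gives $A\cdot\nu_E\geqslant0$. If $f(E)$ is a curve other than a line, then $\nu_E$ is nef. If $f(E)=\ell$, then $\nu_E\cdot\ell'\geqslant0$ for all $\ell'\ne\ell$. The sixteen lines skew to $\ell$ have sum $4(A+\ell)$, so in this case $\nu_E\cdot\ell\geqslant-A\cdot\nu_E$.

Put $\sigma_E=(A\cdot\nu_E)(A\cdot f_*E)\geqslant0$. In all cases we have shown that
\[\nu_E\cdot f_*E\geqslant-\sigma_E.\]
We have also shown that $\sigma_E\geqslant1$ whenever $\nu_E$ and $f_*E$ are both nonzero.

Put $m=A\cdot f_*M$ and $\sigma=\sum_E\sigma_E$. Take $L=A$, and intersect \eqref{pullback} with the nef class $M$ and \eqref{pushforward} with $A$. This gives
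\[3\deg Z\geqslant m,\qquad 3m=3n+\sigma.\]
Both sides of \eqref{pushforward} are endomorphisms of $\Pic\overline X$. Their traces give
\[m=7n+\sum_E\nu_E\cdot f_*E\geqslant7n-\sigma=10n-3m.\]
Thus $m\geqslant5n/2$, which proves the first assertion.

Suppose now that $Z$ is defined over $\Q$. If $\sigma\geqslant36$, then $m\geqslant13$ and $\deg Z\geqslant5$. So assume $\sigma<36$.

Consider the divisors $E$ with $f_*E\ne0$ and $\nu_E\notin\Z A$. There is at least one, by \eqref{pushforward} with a nonzero $L$ orthogonal to $A$. By the orbit sizes in \S\ref{lines}, these divisors form a single Galois orbit of $27$ elements, each with $\sigma_E=1$. Thus $f_*E$ is a line $\ell_E$ having the same stabilizer as $E$. It follows that $\nu_E\in t\ell_E+\Z A$ for an integer $t$ independent of $E$.

On $A^\perp$, the endomorphism $L\mapsto\sum_\ell(\ell\cdot L)\ell$ commutes with $W$ and has trace $27\cdot(-4/3)$. It is therefore multiplication by $-6$. Now \eqref{pushforward} gives $n=6t$. Hence $n\geqslant6$, and the first assertion gives $\deg Z\geqslant5$.
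\end{proof}

\subsection{Proof of the degree bounds}
\begin{proof}[Proof of Theorem \ref{degrees}]
The entries $372$ follow from Lemma \ref{372}, and the entry $5$ from Lemma \ref{surfaces}. In the remaining cases we may suppose $j\geqslant1$. Let $V$ be the closure of the generic fibre of $Z\cap Y^\circ\to\pi(Z)$. Since $\pi(Z)$ is geometrically integral, Lemma \ref{fibres} applies to $V$ with $\kappa=\Q(\pi(Z))$.

If $\rho=0$, then $Z=V$.

If $\rho=1$, the class of the curve $\pi(Z)$ is a multiple of $A$, so its degree is at least $3$. A general linear combination of the $F_i$ then vanishes on at least three general fibres of $Z$, but not on $Z$. B\'ezout's theorem gives $3\deg Z\geqslant3\deg V$.

If $\rho=2$, we cut $Z$ by $j$ general hyperplanes. The result is an integral surface of degree $\deg Z$, whose degree over $X$ is $\deg V$. Lemma \ref{surfaces} gives $\deg Z\geqslant\frac56\deg V$.
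\end{proof}

\subsubsection{}
For the rest of the article, we fix the weights
\[\alpha=1342,\qquad\beta=997,\qquad\tau=1/2000,\]
and we put
\[a=\alpha\tau=0.671,\qquad b=\beta\tau=0.4985,\qquad\theta_0=2a+6b=4.333.\]

\begin{coro}\label{inequality}
Let $Z$ be as in Theorem \ref{degrees}, of dimension $k\geqslant1$. If $Z$ is not a line or a conic, then
\[a^\rho b^{k-\rho}\deg Z>(1+1/k)^k.\]
If $Z$ is a line or a conic, then $\rho=1$.
\end{coro}
\begin{proof}
The second assertion follows from the table. For the first, the three close cases are
\[3a=2.013>2,\qquad5a^2>2.251>(3/2)^2,\qquad372a^2b^6>2.57>(9/8)^8.\]
They cover $j=0$, and $\rho=2$ with $j\geqslant5$. In every other case, the left-hand side is at least one of
\[18ab,\quad144ab^5,\quad372ab^6,\quad216b^6,\quad15a^2b,\quad120a^2b^4.\]
Each of these exceeds $2.9>e$.
\end{proof}

\section{Rational points on lines and conics}\label{sec curves}
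In this section, we treat the two kinds of subvarieties that Corollary \ref{inequality} leaves out. Implied constants may depend on $Y$, $\theta$ and $\epsilon$.

\subsection{Lines and conics through given points}
For a nonzero $y\in\hY(\Q)$, put
\[\Gamma(y)=\{z\in\mathbb A^{27}\mid y+tz\in\hY\text{ for all }t\}.\]
This closed set has bounded degree. It is stable under the maps $z\mapsto sz+ty$, so each of its components contains $y$.

\begin{lemm}\label{cone}
We have $\dim\Gamma(y)\leqslant3$.
\end{lemm}
\begin{proof}
To $z\in\Gamma(y)$ attach the vector $x(t)=(F_i(y+tz))_i$ of polynomials of degree at most $3$. It satisfies the equation of $X$, and $x(0)$ is fixed. Each polynomial $d_\ell(y+tz)$ has a fixed nonzero constant term. It also divides a fixed linear combination of the entries of $x(t)$, namely a product $d_\ell d_{\ell'}d_{\ell''}$, which is nonzero at $t=0$. Hence $z\mapsto x(t)$ has finite fibres.

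Write $x(t)=g(t)x'(t)$, where $g(0)=1$ and $x'$ has coprime entries and degree $e$. The factor $g$ depends on $3-e$ parameters. The vector $x'$ is determined by a morphism $\P^1\to\overline X$ of degree $e$ sending $0$ to $\pi(y)$. It suffices to show that these morphisms depend on at most $e$ parameters.

This is clear for $e=0$. No line passes through $\pi(y)$, so $e\ne1$, and for $e=2,3$ the morphism is birational onto its image. For a given image it depends on two parameters. Finitely many conics pass through $\pi(y)$. The rational cubics through $\pi(y)$ lie in $72$ pencils of twisted cubics or are singular plane sections, so they depend on at most one parameter.
\end{proof}

By a \textit{frame} we mean a triple of linearly independent vectors $y_0,y_1,y_2\in\Z^{27}$ such that $u^2y_0+uvy_1+v^2y_2\in\hY$ for all $u,v$.

\begin{lemm}\label{frames}
For given $y_0,y_2$ and $K\geqslant1$, there are $O(K^2)$ frames $(y_0,y_1,y_2)$ with $|y_1|\leqslant K$.
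\end{lemm}
\begin{proof}
Suppose that one frame exists. The line joining $y_0$ and $y_2$ is not contained in $Y$. Otherwise every quadric containing $Y$ would contain the plane of the frame, and $Y$ would contain a plane over $\Q$, contrary to Theorem \ref{degrees}. Thus $y_0\notin\Gamma(y_2)$, and Lemma \ref{cone} gives $\dim(\Gamma(y_0)\cap\Gamma(y_2))\leqslant2$.

Let $V$ be the set of complex vectors $y_1$ such that $u^2y_0+uvy_1+v^2y_2\in\hY$ identically. A point of its asymptotic cone has the form $z=\lim s_iy_1^{(i)}$, with $y_1^{(i)}\in V$ and $s_i\to0$. Taking $(u,v)=(1,ts_i)$ and $(ts_i,1)$, we see that $z\in\Gamma(y_0)\cap\Gamma(y_2)$. Hence $\dim V\leqslant2$. Since $V$ has bounded degree, it contains $O(K^2)$ integral points of norm at most $K$.
\end{proof}

\subsection{The exceptional set}
The next result bounds the points on lines and conics of small height in terms of points of smaller height on $Y$.

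\begin{prop}\label{exceptional}
Let $\theta\geqslant4$, and suppose that $\#S(Y;P)\ll P^\theta$ for all $P\geqslant1$. Then for every $P\geqslant2$ there is a set $\cE\subset S(Y;P)$ with the following properties.
\begin{enumerate}
\item $\#\cE\ll P^{(2\theta+4)/3+\epsilon}$.
\item For every line or smooth conic $\gamma\subset Y$ over $\Q$, there is a positive integer $R_\gamma\leqslant P^{O(1)}$ with the following property. If $Q\geqslant P^{2/3}$ is an integer coprime to $R_\gamma$, then each class in $\P^{26}(\Z/Q\Z)$ contains $O(P^\epsilon)$ points of $S(\gamma;P)\setminus\cE$.
\end{enumerate}
\end{prop}
\begin{proof}
The hypothesis implies that $\hY$ has $O(K^\theta)$ nonzero integral points of norm at most $K$. We define $\cE$ as the union of two sets.

\textbf{I. Lines. --} The height of a line is that of its Pl\"ucker point. Let $\cE_1$ consist of the points of $S(Y;P)$ on lines of $Y$ over $\Q$ of height at most $2P^{4/3}$.

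Consider the lines with height in $(K/2,K]$. By Minkowski's theorem, each contains a point $y$ with $H(y)\ll K^{1/2}$. There are $O(K^{\theta/2})$ choices for $y$. By Lemma \ref{cone}, the Pl\"ucker points $y\wedge z$ of the lines through $y$ form a closed set of bounded degree and of dimension at most one.

A geometrically integral curve over $\Q$ in this set is the base of a cone in $Y$ of the same degree. That degree is at least $5$, by Theorem \ref{degrees}. A geometrically integral curve of degree $D$ in $\P^n_\Q$ has $O_{n,D,\epsilon}(K^{2/D+\epsilon})$ rational points of height at most $K$ \cite{HB02,Bro}. The other components have $O(1)$ rational points. So there are $O(K^{\theta/2+2/5+\epsilon})$ lines in all.

Each of these lines has $O(P^2/K)$ points of height at most $P$. Summing over dyadic $K\ll P^{4/3}$ gives $\#\cE_1\ll P^{2\theta/3+6/5+\epsilon}$.

For a line $\gamma$ take $R_\gamma=1$. If two distinct points $y,y'\in S(\gamma;P)$ are congruent modulo $Q$, then $Q$ divides $y\wedge y'$. The height of $\gamma$ is then at most $2P^2/Q\leqslant2P^{4/3}$, so $S(\gamma;P)\subset\cE_1$. This proves (2) for lines.

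\textbf{II. Conics of small height. --} Let $c$ be a large constant. Let $\cE_2$ consist of the points of $S(Y;P)$ of the form $u^2y_0+uvy_1+v^2y_2$, where $(y_0,y_1,y_2)$ is a frame, $u,v\in\Z$, and
\begin{equation}\label{small frame}
\begin{gathered}
|y_0|\leqslant K_0,\qquad|y_2|\leqslant K_2,\qquad|y_1|\leqslant(K_0K_2)^{1/2},\\
|u|\leqslant c(P/K_0)^{1/2},\qquad|v|\leqslant c(P/K_2)^{1/2},\qquad K_0K_2\leqslant cP^{2/3}
\end{gathered}
\end{equation}
for some powers of two $K_0,K_2\geqslant1$. For fixed $K_0,K_2$, Lemma \ref{frames} bounds the number of such points by
\[O\big((K_0K_2)^{\theta+1}\cdot P(K_0K_2)^{-1/2}\big)=O\big(P^{(2\theta+4)/3}\big).\]
Thus $\cE=\cE_1\cup\cE_2$ satisfies (1).

\textbf{III. Parametrization of a conic. --} We prove (2) for a conic $\gamma$. We may assume that $S(\gamma;P)$ contains three points $e_1,e_2,e_3$.

Some member of a fixed set of quadrics defining $Y$ does not contain the plane of $\gamma$. In the coordinates $t_1e_1+t_2e_2+t_3e_3$, it gives an equation $c_1t_2t_3+c_2t_1t_3+c_3t_1t_2=0$ for $\gamma$, with nonzero integers $c_i\ll P^2$. So $\gamma$ is parametrized by
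\[\phi(u,v)=-c_1v(u+v)e_1-c_2u(u+v)e_2+c_3uve_3.\]
The coefficient matrix of $\phi$ has a nonzero $3\times3$ minor $\Delta\ll P^9$.

Each point of $S(\gamma;P)$ equals $\phi(w)/g$, where $w\in\Z^2$ is primitive and $g\geqslant1$. Cramer's rule gives $g\mid\Delta$ and $|w|\leqslant P^{O(1)}$. It also shows that, if $Q$ is coprime to $\Delta$ and the points with parameters $w,w'$ are congruent modulo $Q$, then $Q\mid\det(w,w')$.

For each nonzero coordinate $f$ of $\phi$, choose a factorization $c_ff=\xi\xi'$. Here $c_f\leqslant P^{O(1)}$ is a positive integer. The factors $\xi,\xi'$ are linear forms whose coefficients are integers of a field of degree at most $2$, with all conjugates bounded by $P^{O(1)}$. Put $R_\gamma=|\Delta|\prod_fc_f$.

We discard the $O(1)$ points at which one of the linear forms $\xi$ vanishes. We divide the others into \textit{types} according to the integer $g$, the ideals $\mathfrak a_\xi=(\xi(w),R_\gamma)$, and the integers $m_\xi=\lceil\log_2|\xi(w)|\rceil$ at a fixed complex embedding. We have $m_\xi\ll\log P$, so the divisor bound shows that there are $O(P^\epsilon)$ types.

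Fix a type, and put
\begin{align*}
\Lambda&=\{w\in\Z^2\mid\xi(w)\in\mathfrak a_\xi\text{ for all }\xi\},\\
\Omega&=\{w\in\R^2\mid|\xi(w)|\leqslant2^{m_\xi}\text{ for all }\xi\}.
\end{align*}
The parameters of the points of this type lie in $\Lambda\cap\Omega$. The index of $\Lambda$ divides $R_\gamma^2$. For such a parameter $w$, the integer $c_fg$ divides both $R_\gamma$ and $\xi(w)\xi'(w)$, so it divides $\mathfrak a_\xi\mathfrak a_{\xi'}$. Therefore $\phi(\Lambda)\subset g\Z^{27}$. Also $|\phi|\leqslant4gP$ on the symmetric convex body $\Omega$.

\textbf{IV. Two congruent points. --} Suppose that two distinct points of this type are congruent modulo $Q$. Since $Q$ is coprime to $R_\gamma$, their parameters satisfy $|\det(w,w')|\geqslant Q\det\Lambda$. By Minkowski's second theorem, the successive minima of $\Lambda$ with respect to $\Omega$ satisfy
\[\mu_1\mu_2\ll Q^{-1}\leqslant P^{-2/3}.\]
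Take a reduced basis $b_1,b_2$ of $\Lambda$. Then $b_i\in O(\mu_i)\Omega$, and every $ub_1+vb_2\in\Omega$ has $u\ll\mu_1^{-1}$ and $v\ll\mu_2^{-1}$. The identity
\[\phi(ub_1+vb_2)/g=u^2y_0+uvy_1+v^2y_2\]
defines a frame. The bound for $\phi$ on $\Omega$ gives
\[|y_0|\ll\mu_1^2P,\qquad|y_2|\ll\mu_2^2P,\qquad|y_1|\ll\mu_1\mu_2P.\]
Thus \eqref{small frame} holds with $K_0\asymp\mu_1^2P$ and $K_2\asymp\mu_2^2P$, provided that $c$ is large enough. All points of this type then lie in $\cE_2$.

Outside $\cE$, each type therefore has at most one point in each class modulo $Q$. This proves (2).
\end{proof}

\section{Construction of determinants}\label{sec det}
In this section, we define the congruence classes and construct one auxiliary hypersurface on a given subvariety of $Y$.

\subsection{Cells}\label{cells}
Choose an integer $N$ such that $\pi\colon Y^\circ\to X$ extends to a morphism of smooth schemes over $\Z[1/N]$, given by the same equations. We say that a prime $p$ is \textit{admissible} for $y\in Y(\Q)$ if $p\nmid N\Nm(y)$. The \textit{$p$-cell} of $y$ is then the pair
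\[\big(y\bmod p^\beta,\ \pi(y)\bmod p^\alpha\big).\]
By smoothness, the first entry has $O(p^{8\beta})$ values. For each of them, the second entry has at most $p^{2(\alpha-\beta)}$ values. So there are $O(p^{2\alpha+6\beta})$ cells.

For a finite set $I$ of admissible primes, the \textit{$I$-cell} of $y$ is the family of its $p$-cells for $p\in I$. We put $q_I=\prod_{p\in I}p$.

\subsection{Local coordinates}
Fix an integer $D_0$. In the rest of this section, implied constants may also depend on $D_0$.

Let $Z\subset Y_{\overline\Q}$ be an integral closed subvariety of dimension $k\geqslant1$ and degree at most $D_0$. We say that $Z$ is \textit{determined} if every form of degree $D_0$ that vanishes on $S(Z;P)$ vanishes on $Z$.

In that case, the forms of degree $D_0$ vanishing on $Z$ are the kernel of an integral matrix with entries at most $P^{D_0}$. They have a basis of integral forms with coefficients at most $P^{O(1)}$. Since $D_0\geqslant\deg Z$, these forms define $Z$ as a set, and as a scheme at its smooth points \cite{Mum}. Hence $Z$ is defined over $\Q$. It has a rational point, so it meets $Y^\circ$. Put $\rho=\dim\pi(Z)$.

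\begin{lemm}\label{coordinates}
Let $Z$ be determined. After renumbering the coordinates, there are functions $z_1,\ldots,z_\rho$ of the form $F_i/F_0$, functions $z_{\rho+1},\ldots,z_k$ of the form $y_i/y_0$, and an integral form $J_Z$ with the following properties.
\begin{enumerate}
\item The form $J_Z$ is divisible by $y_0F_0$ and does not vanish on $Z$. It has degree $O(1)$ and coefficients at most $P^{O(1)}$.
\item Let $y\in Z(\Q)$ and $p\nmid J_Z(y)$. On the set of points of $Z(\Q_p)$ congruent to $y$ modulo $p$, all the functions $y_i/y_0$ are power series over $\Z_p$ in the $z_i-z_i(y)$.
\end{enumerate}
\end{lemm}
\begin{proof}
At a general point, $Z$ is smooth and the differential of $\pi|_Z$ has rank $\rho$. We can therefore choose $26-k$ of the basis forms $f_i$, and functions $z_i$ of the stated shape, such that the Jacobian determinant of $(f,z)$ on the chart $y_0=1$ does not vanish identically on $Z$. Let $J_Z$ be $y_0F_0$ times the homogenized numerator of this determinant.

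If $p\nmid J_Z(y)$, the inverse function theorem over $\Z_p$ expresses the affine coordinates on the residue disc of $y$ as power series in the $f_i$ and the $z_i-z_i(y)$. We then set $f_i=0$.
\end{proof}

\subsection{Auxiliary hypersurfaces}
The following is a weighted form of the determinant estimates in \cite{HB02,Sal07}.

\begin{prop}\label{determinant}
Let $Z$ be determined, and let $I$ be a set of primes with $q_I\geqslant P^\tau$. Let $\cA\subset S(Z;P)$ be a set of points with the same $I$-cell, such that $J_Z(y)$ is coprime to $q_I$ for all $y\in\cA$.
\begin{enumerate}
\item If $Z$ is a line or a conic, then the points of $\cA$ are congruent modulo $q_I^\alpha$.
\item Otherwise, if $P$ is large enough in terms of $D_0$, there is a form of degree $O(1)$ that vanishes on $\cA$ but not on $Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $y\in\cA$ and $p\in I$. On $\cA$, the function $z_i-z_i(y)$ is divisible by $p^\alpha$ for $i\leqslant\rho$, and by $p^\beta$ for $i>\rho$. For a line or a conic we have $k=\rho=1$, so Lemma \ref{coordinates} gives (1).

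For (2), put $D=\deg Z$ and let $m\geqslant D$. The variety $Z$ projects birationally onto a hypersurface of degree $D$ in $\P^{k+1}$. We can therefore choose
\[n=\binom{m+k+1}{k+1}-\binom{m-D+k+1}{k+1}\sim\frac{Dm^k}{k!}\]
monomials of degree $m$ that are linearly independent on $Z$. Let $\Delta$ be the determinant of their values at $n$ points of $\cA$. Then $|\Delta|\leqslant n!\,P^{mn}$.

Divide each row by the $p$-adic unit $y_0^m$, and expand the entries by Lemma \ref{coordinates}. Give the first $\rho$ variables weight $\alpha$ and the others weight $\beta$. Every nonzero term in the Cauchy--Binet expansion involves $n$ distinct monomials in these variables. Hence $p^{w(n)}$ divides $\Delta$, where $w(n)$ is the sum of the $n$ smallest weights of monomials.

The number of monomials of weight at most $t$ is asymptotic to $t^k/(k!\,\alpha^\rho\beta^{k-\rho})$. As $m\to\infty$, it follows that
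\[\tau w(n)\sim\frac k{k+1}\big(a^\rho b^{k-\rho}D\big)^{1/k}mn.\]
By Corollary \ref{inequality}, the coefficient of $mn$ exceeds $1$. There are finitely many triples $(k,\rho,D)$, so we can choose $m=O(1)$ with $\tau w(n)\geqslant mn+1$.

Now $\Delta$ is divisible by $q_I^{w(n)}\geqslant P^{mn+1}$, so it vanishes once $P>n!$. The evaluation matrix of our monomials on $\cA$ thus has rank less than $n$. A nonzero element of its kernel is the required form.
\end{proof}

\section{Proof of the main theorems}\label{sec proof}
In this section, we apply Proposition \ref{determinant} eight times. An auxiliary variety constructed from one cell may have bad reduction at that cell. To avoid this, we work with many moduli at once. If different moduli give different varieties through a point, we intersect them. If they all give the same variety, we can choose a modulus at which it has good reduction.

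\subsection{Systems of auxiliary varieties}
Assume the hypothesis of Proposition \ref{exceptional}, and let $\cE$ be the set given there. Fix $\epsilon>0$ and an integer $r\geqslant1$ with $8\theta_0/r\leqslant\epsilon$. We suppose that $P$ is large, and we use only primes in the interval
\[[P^{\tau/r},2P^{\tau/r}].\]
If $r\leqslant\#I\leqslant r+8$, then $q_I\geqslant P^\tau$. By \S\ref{cells}, the number of $I$-cells is
\begin{equation}\label{cell count}
O\big(q_I^{2\alpha+6\beta}\big)=O\big(P^{\theta_0+\epsilon}\big).
\end{equation}

\begin{defi}
Let $0\leqslant k\leqslant8$. A \textit{system of level $k$} consists of the following data:
\begin{itemize}
\item a set $\cA\subset S(Y;P)\setminus\cE$;
\item a finite set $\cS$ of primes in the above interval, admissible for all points of $\cA$;
\item for each $y\in\cA$ and each $I\subset\cS$ with $\#I=r+8-k$, an integral closed subvariety $Z(y,I)\subset Y_{\overline\Q}$ of dimension at most $k$ that contains $y$.
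\end{itemize}
We require that $Z(y,I)$ depend only on $I$ and on the $I$-cell of $y$. The \textit{degree} of the system is the largest degree of the $Z(y,I)$.
\end{defi}

\begin{lemm}\label{step}
Let $k\geqslant1$ and $D_0\geqslant1$. There is an integer $D_1$ with the following property. For every $s_1\geqslant r+9$ there is an integer $s_0\geqslant s_1$ such that, for large $P$, every system of level $k$ and degree at most $D_0$ with $\#\cS=s_0$ satisfies one of the following.
\begin{enumerate}
\item $\#\cA\ll P^{\theta_0+2\epsilon}$.
\item There is a system of level $k-1$ and degree at most $D_1$, with sets $\cA_1$ and $\cS_1$ such that $\#\cA_1\gg\#\cA$ and $\#\cS_1=s_1$.
\end{enumerate}
The implied constants are independent of $P$ and of the system.
\end{lemm}
\begin{proof}
Put $r'=r+8-k$. Several times we will divide $\cA$ into a number of parts that is bounded independently of $P$, and keep a largest part. We call this \textit{refining}.

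We begin with a reduction. Let $\#\cS_1=s_1$. Suppose that for each $y\in\cA$ and each $J\subset\cS_1$ with $\#J=r'+1$ we have a closed set $V(y,J)\ni y$. Suppose that it has dimension at most $k-1$, that the sum of the degrees of its components is at most $D_1$, and that it depends only on $J$ and the $J$-cell of $y$. Number the components of each such set. After refining, for each $J$ every point $y$ lies on the component with the same number. These components form a system as in (2).

It is also enough to have such sets for the subsets of size $r'$, since we may drop the largest prime of $J$.

For $y\in\cA$, call a subset $J\subset\cS$ of size $r'+1$ \textit{stable} if the varieties $Z(y,I)$, for $I\subset J$ with $\#I=r'$, are all equal. After refining, the stable subsets are the same for all $y$. Let $s_2\geqslant s_1$ be an integer to be chosen below. By Ramsey's theorem, if $s_0$ is large enough, there is a set $\cS_2\subset\cS$ of size $s_2$ in which either no subset $J$ is stable or all are.

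\textbf{Case I. --} Suppose that none is stable. For each $J$, let $V(y,J)$ be the intersection of the first two distinct varieties $Z(y,I)$ with $I\subset J$, in a fixed ordering of the sets $I$. It has dimension at most $k-1$, and the sum of the degrees of its components is at most $D_0^2$. It depends only on $J$ and the $J$-cell of $y$. The reduction gives (2).

\textbf{Case II. --} Suppose that all are stable. Any two subsets of $\cS_2$ of size $r'$ are joined by a chain in which one prime changes at a time. Hence $Z(y,I)=Z_y$ is independent of $I\subset\cS_2$. For each such $I$, the variety $Z_y$ depends only on the $I$-cell of $y$.

After refining, all points of $\cA$ fall under the same one of the following alternatives. In the first three, the reduction gives (2).
\begin{itemize}
\item The dimension of $Z_y$ is less than $k$. We take $V=Z_y$.
\item The variety $Z_y$ has dimension $k$ and is not determined. We cut it by a form of degree $D_0$, depending only on $Z_y$, that vanishes on $S(Z_y;P)$ but not on $Z_y$.
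\item The variety $Z_y$ is determined of dimension $k$, and $J_{Z_y}(y)=0$. We cut it by $J_{Z_y}$.
\item The variety $Z_y$ is determined of dimension $k$, and $J_{Z_y}(y)\ne0$.
\end{itemize}

In the last alternative, we refine so that either all or none of the $Z_y$ are lines or conics. Call a prime \textit{bad} for $y$ if it divides $J_{Z_y}(y)$, or if $Z_y$ is a line or a conic and the prime divides $R_{Z_y}$. These nonzero integers are at most $P^{O(1)}$, with an exponent depending only on $Y$ and $D_0$. So at most $c$ primes of our interval are bad for $y$, where $c$ depends only on $Y$, $D_0$ and $r$.

We choose $s_2=s_1+c$. After refining, there is a set $\cS_1\subset\cS_2$ of size $s_1$ that contains no bad prime for any $y\in\cA$.

Suppose that the $Z_y$ are not lines or conics. For each $I\subset\cS_1$ of size $r'$, apply Proposition \ref{determinant}(2) to the points of $\cA$ in each $I$-cell. They share the same variety $Z_y$, and we cut it by the resulting form. The reduction gives (2).

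Suppose that the $Z_y$ are lines or conics, and fix one such $I$. By Proposition \ref{determinant}(1), the points of $\cA$ in one $I$-cell are congruent modulo $Q=q_I^\alpha\geqslant P^a\geqslant P^{2/3}$. They lie on one curve $Z_y$ and outside $\cE$. By Proposition \ref{exceptional}(2), there are $O(P^\epsilon)$ of them. Now \eqref{cell count} gives (1).

In every case, the degree bound $D_1$ depends only on $Y$ and $D_0$, and not on $s_1$.
\end{proof}

\subsection{Counting rational points}
\begin{prop}\label{non exceptional}
We have $\#(S(Y;P)\setminus\cE)\ll P^{\theta_0+2\epsilon}$.
\end{prop}
\begin{proof}
Starting from the degree bound $372$ at level $8$, Lemma \ref{step} gives degree bounds at levels $7,6,\ldots,0$. Starting from $r+9$ primes at level $0$, it then gives the numbers of primes required at levels $1,2,\ldots,8$. None of these numbers depends on $P$.

For $y\in S(Y;P)$ we have $0<|\Nm(y)|\ll P^{27}$, so only $O(1)$ primes of our interval are inadmissible for $y$. We choose a sufficiently large fixed number of primes in the interval and refine. This gives a set $\cS$ of the required size whose primes are admissible for a positive proportion of $S(Y;P)\setminus\cE$. Setting $Z(y,I)=Y_{\overline\Q}$, we obtain a system of level $8$.

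Apply Lemma \ref{step} repeatedly. If alternative (1) occurs at some level, we are done. Otherwise we reach a system of level $0$ that still contains a positive proportion of the points. There $Z(y,I)=\{y\}$, so a point is determined by its $I$-cell. The result follows from \eqref{cell count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsor theorem}]
Let $\theta^*$ be the infimum of the numbers $\theta\geqslant4$ such that $\#S(Y;P)\ll P^\theta$. Clearly $\theta^*\leqslant27$. For every $\theta>\theta^*$ and $\epsilon>0$, Propositions \ref{exceptional} and \ref{non exceptional} give
\[\#S(Y;P)\ll P^{\theta_0+2\epsilon}+P^{(2\theta+4)/3+\epsilon}.\]
Hence $\theta^*\leqslant\max\{\theta_0,(2\theta^*+4)/3\}$. The inequality $\theta^*\leqslant(2\theta^*+4)/3$ would imply $\theta^*\leqslant4$. In both cases, $\theta^*\leqslant\theta_0=4.333$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
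We may assume $X(\Q)\ne\varnothing$. Let $Y_1,\ldots,Y_h$ be the eightfolds attached to the finitely many torsors of \S\ref{def Y}. By Proposition \ref{lifting} and Theorem \ref{torsor theorem}, there is a constant $c$ such that
\[\#S(X;B)\leqslant\sum_{i=1}^h\#S(Y_i;cB^{1/3})\ll_{X,\epsilon}B^{4.333/3+\epsilon}.\]
Since $4.333<13/3$, a small enough $\epsilon$ gives the assertion.
\end{proof}

\begin{rema}
Theorem \ref{degrees} needs a hypothesis on the Galois action. For a split surface, setting the six coordinates of a sixer equal to one another gives a Veronese threefold of degree $8$ that dominates $X$, whereas the table requires degree $15$. Extending Theorem \ref{main} to all smooth cubic surfaces would require a separate treatment of such subvarieties.
\end{rema}

\end{document}
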